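\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\sqrt{-1}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Somewhere dense entire curves]{Somewhere dense entire curves in hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When its obstruction classes vanish, Ueda's theory yields entire curves around a complex torus with flat normal bundle.
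We construct entire curves around a Lagrangian torus of any codimension in the presence of an obstruction.
As an application, every hyperk\"ahler manifold of $K3^{[n]}$, generalized Kummer or O'Grady type whose period plane contains no non-zero rational vector has an entire curve which is dense in an open set, and hence Zariski dense.
\end{abstract}

\section{Introduction}

The neighborhood of a complex torus with flat normal bundle is one of the few known sources of transcendental entire curves in compact manifolds.
In this paper we use tori of higher codimension to construct such curves in hyperk\"ahler manifolds.

We begin with the classical picture.
Let $C$ be an elliptic curve in a surface, with Diophantine flat normal bundle.
By Ueda's theorem \cite{U}, a neighborhood of $C$ is foliated by entire curves, and each of them other than $C$ is dense in a Levi-flat hypersurface.
Koike \cite{K} extended the theory to codimension two and applied it to the blow-up of $\mathbb{P}^3$ at $8$ points.
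The arithmetic hypothesis has recently been removed for anti-canonical curves \cite{CFSTZ}, and for transverse intersections of sections of one line bundle on a compact K\"ahler manifold \cite{KT}.
By gluing two flat neighborhoods, Koike and Uehara \cite{KU} obtained K3 surfaces with Zariski dense entire curves.

These are instances of a general prediction.
Campana \cite[\S 9]{C} conjectured that every special compact K\"ahler manifold, and in particular every one with trivial canonical bundle, contains a Zariski dense entire curve, and even a dense one (see also \cite{CW}).
For surfaces we refer to \cite{BLu}.
Our interest is in {\it hyperk\"ahler manifolds}, that is, simply connected compact K\"ahler manifolds $X$ such that $H^{2,0}(X)$ is spanned by a symplectic form.
Verbitsky \cite{V2} used the density of monodromy orbits of periods to prove that they contain some entire curve, and the vanishing of the Kobayashi pseudo-distance is known in many cases \cite{KLV}, \cite{KL}.
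Those arguments pass to a limit and do not control the closure of the curve.
We prove the following.

\begin{theorem}\label{main}
Let $X$ be a hyperk\"ahler manifold with $b_2(X)\geq 7$. Assume that
$(i)$ some deformation of $X$ has a non-isotrivial Lagrangian fibration,
$(ii)$ some projective deformation of $X$ contains a prime divisor of negative Beauville--Bogomolov square, and
$(iii)$ $H^{2,0}(X)\oplus H^{0,2}(X)$ contains no non-zero rational class.
Then there is a holomorphic map $f\colon\C^*\to X$ such that the closure of $f(\C^*)$ has non-empty interior.
The same holds for every sufficiently small deformation of $X$.
\end{theorem}

We call such a map {\it somewhere dense}.
The conditions $(i)$ and $(ii)$ concern only the deformation type.
The manifold $X$ itself may be projective of Picard number one, or may contain no compact curve at all.

\begin{corollary}\label{main_cor}
Let $X$ be a hyperk\"ahler manifold of type $K3^{[n]}$, ${\rm Kum}_n$, ${\rm OG}6$ or ${\rm OG}10$ which satisfies $(iii)$.
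Then $X$ contains a somewhere dense, and hence Zariski dense, entire curve.
In any family of manifolds of these types over a connected manifold with non-constant period map, the conclusion holds on an open set of full measure.
\end{corollary}

Two things are not proved here.
We do not obtain a curve which is dense in all of $X$, and we do not treat all the periods which violate $(iii)$.
The latter form a countable union of totally real submanifolds of the period domain.

The idea of the proof is as follows.
A Lagrangian torus $A\subset X_0$ has trivial normal bundle and is swept out by copies of $\C^*$.
In a general deformation of $X_0$, an obstruction class in $H^1(A,N_{A/X_0})$ makes these curves drift away from $A$.
Now suppose that $A$ meets a divisor ruled by rational curves.
Each time one of our cylinders crosses the divisor, we are free to attach the rational curve or not, and this choice shifts its Laurent coefficients by a residue.
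Infinitely many such choices cancel the drift of the constant coefficient.
They also hold the growing linear coefficient in check, and this allows us to aim the curve at any point of a small open set.

Several ingredients come from elsewhere.
The modification in Lemma \ref{lem:flop} is that of Burns and Rapoport \cite{BR}.
Attaching rational curves in order to remove obstructions is a familiar device for compact curves (see \cite{GHS}).
The mechanism in \S 3 is an infinite-dimensional form of the blenders of Bonatti and D\'iaz \cite{BD}.
The passage from an open set of periods to all the periods in $(iii)$ follows \cite{V2}.

In \S 2 we collect results on hyperk\"ahler manifolds and compute the residue mentioned above.
In \S 3 we define systems of annuli and show that they produce somewhere dense curves.
Theorem \ref{main} is proved in \S 4, and Corollary \ref{main_cor} in \S 5.

\section{Preliminaries}

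\subsection{A review of hyperk\"ahler manifolds}

Fix a connected component $\mathfrak{M}$ of the moduli space of marked hyperk\"ahler manifolds of dimension $2n$, with Beauville--Bogomolov lattice $(\Lambda,q)$ of signature $(3,b_2-3)$, where $b_2\geq 7$.
Let $\Gamma\subset O(\Lambda)$ be the stabilizer of $\mathfrak{M}$, and let
\[
\mathbb{D}=\{[\Omega]\in\mathbb{P}(\Lambda_\C)\mid q(\Omega)=0,\ q(\Omega,\overline\Omega)>0\}.
\]
The period map $\mathfrak{M}\to\mathbb{D}$ is a local isomorphism.
The {\it plane} of $[\Omega]$ is the real span of $\Re\Omega$ and $\Im\Omega$.
The periods whose plane contains a given vector $v\neq0$ are the points $[v+\ii w]$ with $w$ real, $q(v,w)=0$ and $q(w)=q(v)>0$.
They form a totally real, real analytic submanifold.
A prime divisor $E$ with $q(E)<0$ is called {\it prime exceptional}.

\begin{theorem}\label{thm:known}
$(a)$ {\rm(\cite{V1}, \cite{H})} The group $\Gamma$ has finite index in $O(\Lambda)$. Two members of $\mathfrak{M}$ with the same period are bimeromorphic. A member which has an integral $(1,1)$-class of positive square is projective.

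$(b)$ {\rm(\cite{V2})} If the plane of $[\Omega]$ contains no non-zero rational vector, then $\Gamma\cdot[\Omega]$ is dense in $\mathbb{D}$.

$(c)$ {\rm(\cite{Mat}, \cite{B})} Let $X\to B$ be a Lagrangian fibration and $e$ the pull-back of an ample class. Then $q(e)=0$, every smooth fiber $A$ is an abelian variety, and the kernel of $H^2(X,\Q)\to H^2(A,\Q)$ is $e^\perp$. The fibration deforms with $X$ over the hypersurface of the Kuranishi space on which $e$ remains of type $(1,1)$. If it is not isotrivial, its Kodaira--Spencer map is injective at a general point of $B$.

$(d)$ {\rm(\cite[\S 6]{Mar})} Let $E$ be a prime exceptional divisor on a projective member of $\mathfrak{M}$. The reflection in its class is integral. A dense Zariski open subset of $E$ has a proper fibration whose general fiber is a smooth rational curve, or a pair of homologous smooth rational curves, of total class $-2q(E,\cdot)/q(E)$. If a class $\rho\in\Gamma\cdot[E]$ is of type $(1,1)$ on a projective member $X_0$ of $\mathfrak{M}$, then the reflection in $\rho$ is a product of reflections in prime exceptional divisors of $X_0$.
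\end{theorem}

Let $C$ be a component of a general fiber in $(d)$, and let $T_C^\perp\subset T_X|_C$ be the symplectic orthogonal of $T_C$.
The nearby curves form a $\mathbb{P}^1$-bundle $P$ over a polydisc.
The pull-back of the symplectic form to $P$ comes from the polydisc, so we obtain a generically injective map $\mathcal{O}_C^{2n-2}\to T_C^\perp/T_C$.
Both bundles have rank $2n-2$ and degree zero, so it is an isomorphism.
After shrinking, $P$ is therefore embedded in $X$ as a smooth hypersurface, and $T_P|_C=T_C^\perp$.

\subsection{Some fundamental results}

The following is a standard consequence of Siu's Stein neighborhood theorem (\cite{S}, see also \cite[\S 3.3]{F}).

\begin{lemma}\label{lem:siu}
Let $Z\to S$ be a holomorphic submersion, $g\colon Y\to S$ a holomorphic map of complex manifolds, and $Y_0\subset Y$ a closed Stein submanifold.
Then every holomorphic lift of $g|_{Y_0}$ to $Z$ extends to a lift of $g$ on a neighborhood of $Y_0$.
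\end{lemma}

Let $\mathcal{X}\to\Delta$ be a deformation of $X_0$ over a disc with coordinate $\tau$, with a holomorphic family of symplectic forms $\Omega_\tau$.
Let $C\subset P\subset X_0$ be as above, and set $\gamma=\frac{d}{d\tau}\big|_{\tau=0}\int_C\Omega_\tau$.

\begin{lemma}\label{lem:flop}
Assume $\gamma\neq0$.
Then there are a neighborhood $\mathcal{V}$ of $P$ in $\mathcal{X}$, a submersion $\mathcal{V}^+\to\Delta$ with the same central fiber $V_0$ as $\mathcal{V}$, and an isomorphism $\mathcal{V}^+\setminus P\cong\mathcal{V}\setminus P$ over $\Delta$ which is the identity on $V_0\setminus P$.
Near a point of $P$, take fiber coordinates $y$ on $\mathcal{V}$ and $y^+$ on $\mathcal{V}^+$ which agree on $V_0$, and a defining function $s$ of $P$ in $V_0$.
Then, away from $P$,
\[
y=y^++\tau\,\xi(y^+)+O(\tau^2),\qquad
\iota_\xi\Omega_0=-\frac{\gamma}{2\pi\ii}\,\frac{ds}{s}+(\text{holomorphic}).
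\]
\end{lemma}

\begin{proof}
The form $\Omega_0$ identifies $N_{P/X_0}|_C$ with $\Omega^1_C$.
Thus $N_{P/\mathcal{X}}|_C$ is an extension of $\mathcal{O}_C$ by $\Omega_C^1$.
Its class is the restriction to $C$ of the contraction of $\Omega_0$ with the Kodaira--Spencer class, which is non-zero since $\gamma\neq 0$.
Hence $N_{P/\mathcal{X}}|_C=\mathcal{O}(-1)^{\oplus2}$.
Blow up $P$ in an open set $\mathcal{V}$ in which it is closed.
The exceptional divisor $G$ is a $\mathbb{P}^1\times\mathbb{P}^1$-bundle over the polydisc with normal bundle of bidegree $(-1,-1)$.
By \cite{FN}, its other ruling can be blown down, which gives a manifold $\mathcal{V}^+$.
The strict transform of $V_0$ meets each $\mathbb{P}^1\times\mathbb{P}^1$ transversally in a smooth curve of bidegree $(1,1)$.
So it maps isomorphically onto the divisor of $\tau$ in $\mathcal{V}^+$.
This proves the first assertion.

A change of coordinates changes $\xi$ by a holomorphic vector field.
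Take $y=(x,s,w)$, where $w|_P$ is the projection to the polydisc.
On the blow-up we have coordinates $(x,s,w,\tau/s)$, and $G=\{s=0\}$.
The functions $x^+-x$, $s^+-s$ and $w^+-w$ vanish on $\{\tau/s=0\}$.
The last two also vanish on $G$, and so they are divisible by $\tau$.
Therefore $\xi$ is a holomorphic multiple of $s^{-1}\partial_x$ plus a holomorphic field.
As $T_P|_C=T_C^\perp$, we get $\iota_\xi\Omega_0=\alpha\,ds/s+(\text{holomorphic})$ with $\alpha$ holomorphic.

To compute $\alpha$ at $p\in P$, take a small disc $D_0\subset V_0$ transverse to $P$ at $p$.
Extend it to families of holomorphic discs $D_\tau$ in $\mathcal{V}$ and $D_\tau^+$ in $\mathcal{V}^+$.
For $\tau\neq0$ both lie in $X_\tau$, and their boundaries are joined by a thin annulus $I_\tau$.
The strict transform of the surface $\bigcup D^+_\tau$ is its blow-up at $p$, and the exceptional curve maps isomorphically onto a fiber of $P\subset\mathcal{V}$.
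Thus the cycle $D_\tau^+-D_\tau-I_\tau$ is homologous to $C$.
Since $\Omega_\tau$ vanishes on holomorphic discs,
\[
\gamma\tau+O(\tau^2)=-\int_{I_\tau}\Omega_\tau=-\tau\int_{\partial D_0}\iota_\xi\Omega_0+O(\tau^2).
\]
Hence $\gamma=-2\pi\ii\,\alpha(p)$.
\end{proof}

\section{The definition and some basic properties of systems of annuli}

\subsection{The definition of a system}

A {\it type} consists of numbers $r>1$, $\theta>1$ and $C_0>0$, a unipotent matrix $M\in GL_d(\C)$, and a compact convex neighborhood $Q$ of $0$ in $\C^d$.
For a given type we use a norm $|\cdot|$ on $\C^d$ for which $M$ and $M^{-1}$ have operator norm at most $r^{1/4}$.
Such a norm exists because $M$ is unipotent.
Let $B(R)$ be the closed ball of radius $R$, and set
\[
U=\{\theta^{-2}\leq|z|\leq\theta^2\},\qquad U'=\{\theta^{-2}\leq|z|\leq r\theta^2\}.
\]
Let $\mathcal{H}$ be the Banach space of Laurent series $x=\sum_{k\in\Z}x_kz^k$ with $x_k\in\C^d$ and $\|x\|=\sum|x_k|\theta^{|k|}<\infty$.
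A holomorphic map on a compact set means one defined on a neighborhood of it.

\begin{definition}\label{def:system}
Let $X$ be a complex manifold of dimension $d$, and let $R'\geq C_0+1$ and $0<\varepsilon<1$.
A {\it system of annuli} on $X$ of the given type, of size $R'$ and error $\varepsilon$, is a non-empty finite directed graph with the following data.
Each vertex $v$ carries a holomorphic map $\Psi_v\colon U\times B(R')\to X$.
Each arrow $v\to v'$ carries a holomorphic map $\Phi\colon U'\times B(3rR')\to X$ and holomorphic maps $p,p'\colon U\to B(C_0)$ with $\|p\|,\|p'\|\leq C_0$.
We require:

$(a)$ For $z\in U\cup rU$, the map $\Phi(z,\cdot)$ is injective near $B(3rR')$.

$(b)$ There are holomorphic maps $g,g'\colon U\times B(R')\to\C^d$ with $|g|,|g'|<\varepsilon$ such that
\begin{align*}
\Psi_v(z,w)&=\Phi\bigl(z,\ w-p(z)+g(z,w)\bigr),\\
\Psi_{v'}(z,w)&=\Phi\bigl(rz,\ M^{-1}(w-p'(z)+g'(z,w))\bigr).
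\end{align*}

$(c)$ For each vertex $v$ and all $y_0,y_1\in Q$, there is an arrow starting at $v$ such that
\[
r^kM(y_k-p_k)+p'_k\in\tfrac12Q\qquad(k=0,1).
\]
\end{definition}

\begin{proposition}\label{prop:open}
If one fiber of a holomorphic submersion carries a system of annuli, then all the nearby fibers carry one of the same type, size and error.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:siu}, the finitely many maps $\Psi_v$ and $\Phi$ deform holomorphically to the nearby fibers.
We keep $p$ and $p'$.
The condition $(a)$ persists, and so the identities in $(b)$ define new maps $g,g'$ close to the old ones.
\end{proof}

\begin{proposition}\label{prop:curve}
For each type there exist $R'$ and $\varepsilon$ with the following property.
If $X$ carries a system of annuli of this type, of size $R'$ and error $\varepsilon$, then there is a somewhere dense holomorphic map $\C^*\to X$.
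\end{proposition}

\subsection{Proof of Proposition \ref{prop:curve}}

Choose $R$ such that $\theta Q\subset B(R)$ and
\begin{equation}\label{eq:R}
C_0+1+r^{-3/4}(R+C_0+1)\leq R.
\end{equation}
Let $\mathcal{B}$ be the set of $x\in\mathcal{H}$ such that $x_0\in Q$ and each of $\sum_{k<0}x_kz^k$, $x_1z$ and $\sum_{k\geq2}x_kz^k$ has norm at most $R$.
Thus $\|x\|\leq4R$ on $\mathcal{B}$.
We choose further positive constants in the following order:
\begin{itemize}
\item $\delta_2$ with $r^2\delta_2\leq1/4$ and $\frac12Q+B(9r^2R\delta_2)\subset Q$;
\item an integer $N$ with $8\theta r^{-N}\leq\delta_2$ and $B((1+4R)r^{-N})\subset Q$;
\item $\delta_1\leq\min(\delta_2/4,\ r^{-3N}/2)$;
\item $\epsilon$, sufficiently small in terms of all of these. In particular $3N\epsilon\leq r^{-3N}/2$.
\end{itemize}
Scalar Laurent series form a Banach algebra for our norm.
Expand $g$ in powers of $w$ and use Cauchy's inequalities.
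We see that, if $R'$ is large and then $\varepsilon$ is small, the map $x\mapsto g(x):=g(z,x(z))$ sends $\{\|x\|\leq5R\}$ to $\mathcal{H}$, is bounded by $\epsilon$, and is $\epsilon$-Lipschitz.
The same holds for $g'$.
This fixes $R'$ and $\varepsilon$.

For an arrow $v\to v'$ and $x,x'\in\mathcal{B}$, we write $x\rightsquigarrow x'$ if
\begin{equation}\label{eq:rel}
(x'-p'+g'(x'))_k=r^kM\,(x-p+g(x))_k\qquad\text{for all }k\in\Z.
\end{equation}
In this case the Laurent series $u=x-p+g(x)$ converges for $\theta^{-1}\leq|z|\leq r\theta$, and it takes values in $B(3rR')$ by the maximum principle.
By $(b)$, near the unit circle we have
\[
\Phi(z,u(z))=\Psi_v(z,x(z)),\qquad\Phi(rz,u(rz))=\Psi_{v'}(z,x'(z)).
\]
Consequently a sequence $(x^j)_{j\in\Z}$ in $\mathcal{B}$ with $x^j\rightsquigarrow x^{j+1}$ along a path $(v_j)$ defines a holomorphic map $f\colon\C^*\to X$ such that
\begin{equation}\label{eq:f}
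f(r^j)=\Psi_{v_j}(1,x^j(1)).
\end{equation}

For $\mu\in\{1,2\}$, write $x=x^-+x^+$, where $x^-$ collects the terms with $k<\mu$.
Then $\mathcal{B}=\mathcal{B}^-\times\mathcal{B}^+$.
A {\it $\mu$-graph} is the graph of a $\delta_\mu$-Lipschitz map $\mathcal{B}^+\to\mathcal{B}^-$.
For $\mu=2$ we require in addition that $x_1\in Q$ on it.
Every $\mu$-graph $G$ contains a point $y$ with $y_1\in Q$.
An arrow is {\it adapted} to $G$ if it satisfies $(c)$ for the coefficients $y_0,y_1$ of some such point.

\begin{lemma}\label{lem:graph}
Let $G$ be a $\mu$-graph and fix an arrow adapted to it.
Then $G'=\{x'\in\mathcal{B}\mid x\rightsquigarrow x'\text{ for some }x\in G\}$ is a $\mu$-graph.
The predecessor $x\in G$ of $x'\in G'$ is unique.
Moreover
\[
x^+=\sum_{k\geq\mu}r^{-k}M^{-1}x'_kz^k+(\text{a $3\epsilon$-Lipschitz function of }x'^+).
\]
In particular, $x^+$ is an $r^{-1/2}$-Lipschitz function of $x'^+$.
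\end{lemma}

\begin{proof}
Let $S$ multiply the $k$-th coefficient by $r^kM$.
Its restrictions to the two summands satisfy $\|S_-\|\leq r^{\mu-3/4}$ and $\|S_+^{-1}\|\leq r^{-\mu+1/4}$.
The relation (\ref{eq:rel}) reads
\begin{equation}\label{eq:fix}
\begin{split}
x^+&=p^+-g(x)^++S_+^{-1}(x'-p'+g'(x'))^+,\\
x'^-&=p'^--g'(x')^-+S_-(x-p+g(x))^-.
\end{split}
\end{equation}
Fix $x'^+\in\mathcal{B}^+$, let $x\in G$, and regard the right-hand side as a function of $(x^+,x'^-)\in\mathcal{B}^+\times\mathcal{B}^-$.
By (\ref{eq:R}), its first component lies in $\mathcal{B}^+$, and the part with $k<0$ of its second component has norm at most $R$.
For $0\leq k<\mu$, the $k$-th coefficient of the second component differs from $r^kM(y_k-p_k)+p'_k$ by at most $r^2(8R\delta_\mu+2\epsilon)$.
Hence it lies in $Q$.
So the function maps $\mathcal{B}^+\times\mathcal{B}^-$ to itself.
Its Lipschitz constant is at most $r^2\delta_\mu+O(\epsilon)<1$, and it has a unique fixed point.
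Thus $G'$ is a graph over $\mathcal{B}^+$.

Let $\Delta x,\Delta x'$ be the differences of two solutions, and let $D=\|\Delta x\|+\|\Delta x'\|$.
By (\ref{eq:fix}),
\[
\|\Delta x^+-S_+^{-1}\Delta x'^+\|\leq\epsilon D,\qquad
\|\Delta x'^--S_-\Delta x^-\|\leq r^2\epsilon D.
\]
Together with $\|\Delta x^-\|\leq\delta_\mu\|\Delta x^+\|$, these give first $D\leq3\|\Delta x'^+\|$ and then
\[
\|\Delta x'^-\|\leq(r^{-1/2}\delta_\mu+6r^2\epsilon)\|\Delta x'^+\|\leq\delta_\mu\|\Delta x'^+\|.
\]
All the assertions follow.
\end{proof}

A {\it chain} is a path $(v_j)$ together with $1$-graphs $G_j$ such that the arrow $v_j\to v_{j+1}$ is adapted to $G_j$ and $G_{j+1}=G_j'$.
By $(c)$, every finite chain can be extended.

\begin{lemma}\label{lem:past}
There are a vertex $v_0$ and a $1$-graph $G_0$ such that each $x^0\in G_0$ is the end of an infinite sequence $\cdots\rightsquigarrow x^{-1}\rightsquigarrow x^0$ in $\mathcal{B}$, along a path ending at $v_0$.
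\end{lemma}

\begin{proof}
For each $J$, take a chain indexed by $-J\leq j\leq0$ which starts from the graph $\{x^-=0\}$.
For $h\in\mathcal{B}^+$, let $x^{J,j}(h)$ be the successive predecessors of the point of the last graph lying over $h$.
Pass to the limit along a fixed non-principal ultrafilter in $J$, coefficient by coefficient.
For each $j$ the vertex and the arrow stabilize, since there are finitely many of them.
The bounds defining $\mathcal{B}$ and the Lipschitz bound in $h$ persist by Fatou's lemma.
Since $\theta>1$, the convergence is uniform on the unit circle, and so (\ref{eq:rel}) persists too.
\end{proof}

\begin{lemma}\label{lem:aim}
Consider a chain indexed by $j-N,\dots,j$.
For $x\in G_j$, let ${\rm ev}(x)$ be the value at $z=1$ of its predecessor in $G_{j-N}$.
Let $w_*$ be the value of ${\rm ev}$ at the point with $x^+=0$.
Then, for each $w$ with $|w-w_*|\leq r^{-3N}$, the set $\{x\in G_j\mid{\rm ev}(x)=w\}$ is a $2$-graph.
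\end{lemma}

\begin{proof}
Parametrize $G_j$ by $h=\sum_{k\geq1}h_kz^k$.
By Lemma \ref{lem:graph},
\[
{\rm ev}=w_*+M^{-N}\sum_{k\geq1}r^{-kN}h_k+\eta(h),
\]
where $\eta(0)=0$ and $\eta$ has Lipschitz constant at most $3N\epsilon+\delta_1\leq r^{-3N}$.
The equation ${\rm ev}=w$ becomes
\[
h_1=r^NM^N(w-w_*)-\sum_{k\geq2}r^{-(k-1)N}h_k-r^NM^N\eta(h).
\]
The right-hand side is $2r^{-N}$-Lipschitz in $h$ and has norm at most $(1+4R)r^{-N}$.
So the equation has a unique solution $h_1$, which lies in $Q$, and $h_1z$ is a $4\theta r^{-N}$-Lipschitz function of $\sum_{k\geq2}h_kz^k$.
Since $4\theta r^{-N}+2\delta_1\leq\delta_2$, the lemma follows.
\end{proof}

We now consider the finite chains of length at least $N$ which start from $(v_0,G_0)$.
Cover $B(4R)$ by finitely many open balls of diameter less than $r^{-3N}$, each of which meets $B(4R)$.
To a chain ending at time $j$, assign a {\it color} $(v_{j-N},O)$, where $O$ is one of these balls containing $w_*$.
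There are a chain $\mathfrak{c}$ and a color $(v,O)$ such that every extension of $\mathfrak{c}$ has a further extension of that color.
Indeed, otherwise we could exclude the finitely many colors one after another by extending, which is absurd.

Let $(w_i)$ be a dense sequence in $O$.
Starting from $\mathfrak{c}$, perform the following for $i=1,2,\dots$.
First extend the chain until it has the color $(v,O)$, say at time $j_i$.
By Lemma \ref{lem:aim}, $G_{j_i}$ contains a $2$-graph on which ${\rm ev}=w_i$.
Then extend the chain $i$ more times, by arrows adapted to this $2$-graph and its successors.
This is allowed: an arrow adapted to a $2$-graph is adapted to any $1$-graph containing it, and the inclusion passes to the successors.

We obtain an infinite chain.
By Lemma \ref{lem:graph}, the sets of predecessors in $G_j$ of the points of $G_{j+k}$ decrease with $k$ and have diameter $O(r^{-k/2})$.
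So they shrink to points $x^j\in G_j$, and $x^j\rightsquigarrow x^{j+1}$.
By Lemma \ref{lem:past}, this sequence extends to all $j\in\Z$ and defines $f\colon\C^*\to X$.
Some point of $G_{j_i+i}$ has its predecessor in the $2$-graph $\{{\rm ev}=w_i\}$.
Hence $|x^{j_i-N}(1)-w_i|=O(r^{-i/2})$.
By (\ref{eq:f}), the closure of $f(\C^*)$ contains $\Psi_v(1,O)$, which is open by $(a)$ and $(b)$.
\hfill$\Box$

\section{Proof of Theorem \ref{main}}

Let $\mathfrak{M}$ be a component containing $X$.
We construct a system of annuli on one member of $\mathfrak{M}$.

\subsection{The choice of the central fiber}

\begin{lemma}\label{lem:center}
Some projective member $X_0$ of $\mathfrak{M}$ has a non-isotrivial Lagrangian fibration, with class $e$, and prime exceptional divisors $E_1,E_2,E_3$ such that $q(E_i,e)\neq0$ and $e,E_1,E_2,E_3$ are linearly independent.
\end{lemma}

\begin{proof}
By $(i)$ and Theorem \ref{thm:known} $(c)$, there are a primitive isotropic $e\in\Lambda$ and a non-empty open set $\mathcal{O}\subset\mathbb{D}\cap e^\perp$ consisting of periods of non-isotrivial fibrations with class proportional to $e$.
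The lattice $\overline\Lambda=e^\perp/\Z e$ has signature $(2,b_2-4)$, and $\mathbb{D}\cap e^\perp$ is an affine line bundle over its period domain.
A primitive class with integral reflection has square dividing twice the discriminant of $\Lambda$.
So the negative classes of this kind in $e^\perp$ define a locally finite family of hyperplanes in the period domain of $\overline\Lambda$.
Shrink $\mathcal{O}$ so as to avoid them.
Then $q(E,e)\neq0$ for every prime exceptional divisor $E$ on a projective member with period in $\mathcal{O}$.

The periods of $\overline\Lambda$ orthogonal to some rational negative definite plane $K$ are dense.
For fixed $K$ they form a complex manifold of dimension $b_2-6\geq1$.
So we can choose $K$ and $[\Omega]\in\mathcal{O}$ orthogonal to $K$ such that the plane of $\Omega$ in $\overline\Lambda_\R$ contains no non-zero rational vector.
For $\lambda$ in a subgroup $\Lambda'$ of finite index in $e^\perp$, the transvection
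\[
T_\lambda(x)=x+q(x,e)\lambda-q(x,\lambda)e-\tfrac12q(\lambda)q(x,e)e
\]
belongs to $\Gamma$.
By the choice of $\Omega$, no non-zero real linear functional is integral on the subgroup $q(\Omega,\Lambda')$ of $\C$.
Hence this subgroup is dense.

The $\Gamma$-orbit of the class given by $(ii)$ spans $\Lambda_\Q$ by Borel's density theorem.
Take $\rho$ in it with $q(\rho,e)\neq0$.
Since
\[
q(\Omega+se,T_\lambda\rho)=q(\Omega,\rho)+q(\rho,e)\bigl(s+q(\Omega,\lambda)\bigr),
\]
we can choose $\lambda\in\Lambda'$ and a small $s$ such that $[\Omega+se]\in\mathcal{O}$ is orthogonal to $\rho'=T_\lambda\rho$.
Let $X_0$ be the fibered manifold with this period.
It is projective, since $e$ and $\rho'$ span an indefinite plane.

Let $V$ be the rational span of the prime exceptional divisors of $X_0$.
If $\kappa\in\Lambda'$ has its image in $K$, then $T_\kappa\rho'$ is of type $(1,1)$, and so it lies in $V$ by Theorem \ref{thm:known} $(d)$.
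As $T_\kappa\rho'\equiv\rho'+q(\rho',e)\kappa$ modulo $e$, we get $\dim(V+\Q e)\geq4$.
\end{proof}

Let $\mathcal{X}\to T$ be the Kuranishi family of $X_0$, with symplectic forms $\Omega_t$.
Let $C_i\subset E_i$ be a rational curve as in \S 2.1, and set $c_i(t)=\int_{C_i}\Omega_t$.
This is a non-zero constant multiple of $q(\Omega_t,E_i)$.
So $c_1,c_2,c_3$ have independent differentials at $0$ on the smooth hypersurface $T'=\{q(\Omega_t,e)=0\}$.

Take a general smooth fiber $A$ of $X_0$.
The Kodaira--Spencer map is injective at $A$.
Moreover there are disjoint dense Zariski open subsets $E_i^*\subset E_i\cap A$ near whose points $E_i$ is smooth, is transverse to $A$, and coincides with a hypersurface $P$ as in \S 2.1.

\subsection{The orbits in the torus}

The fibration deforms over $T'$.
Thus a neighborhood of $A$ in $\mathcal{X}|_{T'}$ has the form
\[
\{(b,t,y)\in B\times T'\times\C^n\}/\Pi(b,t)\Z^{2n},
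\]
where $B\subset\C^n$ is a small ball, $A=\{b=0,\,t=0\}$, and $\Pi(b,t)\colon\R^{2n}\to\C^n$ is a real isomorphism depending holomorphically on $(b,t)$.
We identify $A$ with $\R^{2n}/\Z^{2n}$.
For $x\in A$ and $\mathbf{a}\in\R^{2n}$, define holomorphic charts and a holomorphic flow by
\[
\psi_{x,t}(\beta,\eta)=(\beta,\,t,\,\Pi(\beta,t)x+\eta),\qquad
\phi_\zeta(b,t,y)=(b,\,t,\,y+\zeta\,\Pi(b,t)\mathbf{a}).
\]
Set $a=\Pi(0,0)\mathbf{a}$.
The flow preserves $\Omega_0$.
Indeed, $\phi_\zeta^*\Omega_0-\Omega_0$ is $\zeta$ times the pull-back of a $2$-form on $B$ which is linear in $\mathbf{a}$, and $\phi_1$ is the identity when $\mathbf{a}$ is integral.

We use $d\psi_{x,0}$ to identify $T_xX_0$ with $\C^n\times\C^n$, and call $\beta$ the {\it base component} of $(\beta,\eta)$.
Let $K_\beta=(\partial_\beta\Pi\circ\Pi^{-1})(0,0)$, and let $K''_\beta$ be its antilinear part.
Up to sign, $\beta\mapsto K''_\beta$ is the Kodaira--Spencer map.
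In the coordinates $(b,y)$, the vector $(\beta,\eta)$ has components $(\beta,\eta+K_\beta y)$.
Hence the differential of $\phi_\zeta$ at any point of $A$ is the unipotent matrix
\begin{equation}\label{eq:M}
M_\zeta(\beta,\eta)=\bigl(\beta,\ \eta+\zeta K_\beta a-K_\beta(\zeta a)\bigr)=\bigl(\beta,\ \eta+(\zeta-\overline\zeta)K''_\beta a\bigr).
\end{equation}

For $p\in E_i^*$, let $s$ be a local defining function of $E_i$ such that $\nu_p=ds|_{T_pA}\in(\C^n)^*$ has length one.
The Hermitian form
\[
H_i(\eta,\eta')=\int_{E_i^*}\nu_p(\eta)\overline{\nu_p(\eta')}\,d{\rm vol}(p)
\]
is, up to a positive constant, the average of the translates of the current of integration on $E_i\cap A$.
So it represents a positive multiple of $E_i|_A$.
By Theorem \ref{thm:known} $(c)$ and Lemma \ref{lem:center}, the forms $H_i$ are positive multiples of one positive definite form $H$.
In particular, for each $i$ the $\nu_p$ span $(\C^n)^*$.

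For the moment, choose $\mathbf{a}$ such that $\R\mathbf{a}$ is dense in $A$.
No component of $E_i\cap A$ is then invariant under the flow.
So we may shrink $E_i^*$ and assume $\nu_p(a)\neq0$ on it.
Given $\gamma_1,\gamma_2,\gamma_3\in\C^*$, define $v_p\in T_pX_0$ by
\begin{equation}\label{eq:v}
\iota_{v_p}\Omega_0=\gamma_i\,ds/\nu_p(a)\qquad(p\in E_i^*).
\end{equation}
Since $A$ is Lagrangian, $\Omega_0$ identifies $T_0B$ with $(\C^n)^*$, in a way independent of $p$.
The base component of $v_p$ corresponds to $\gamma_i\nu_p/\nu_p(a)$.

We say that a set of vectors {\it positively spans} if every non-zero real linear functional is negative on one of them.
In that case a finite subset positively spans, and so does any small perturbation of this subset.

\begin{lemma}\label{lem:positive}
We can choose $\gamma_1,\gamma_2,\gamma_3$ so that the base components of the $v_p$ positively span.
\end{lemma}

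\begin{proof}
For $i=1,2$, choose $n$ points $p\in E_i^*$ with independent $\nu_p$.
Let $L_i\in GL_n(\C)$ have the rows $\nu_p/\nu_p(a)$, and put $L=L_2L_1^{-1}$.
Take $\gamma_1=1$, a non-real $\gamma_2$ such that $\overline{\gamma_2}/\gamma_2$ is not an eigenvalue of $\overline L^{-1}L$, and $\gamma_3=-1-\gamma_2$.

Suppose that $\Re(\gamma_i\nu_p(\eta)/\nu_p(a))\geq0$ for all $i$ and all $p\in E_i^*$.
Multiplying by $|\nu_p(a)|^2$ and integrating, we get $\Re(\gamma_iH(\eta,a))\geq0$.
As $\sum\gamma_i=0$, all these inequalities are equalities.
Thus $y=\ii L_1\eta$ and $\gamma_2Ly$ are real vectors, so that $\overline L^{-1}Ly=(\overline{\gamma_2}/\gamma_2)y$.
Hence $\eta=0$.
\end{proof}

Fix such $\gamma_i$.
A {\it crossing} of $x\in A$ is a number $\zeta$ with $\Im\zeta>0$ such that $p=\phi_\zeta(x)$ lies in some $E_i^*$ and $\nu_p(a)\ne0$.
Its {\it residue} is $M_\zeta^{-1}v_p\in\C^{2n}$.

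\begin{lemma}\label{lem:span}
Every $x\in A$ has finitely many crossings whose residues span $\C^{2n}$ and have positively spanning base components.
\end{lemma}

\begin{proof}
For each $h>0$, the set $\{\phi_\zeta(x)\mid\Im\zeta=h\}$ is dense in $A$.
By transversality, given $p\in E_i^*$ there are crossings $\zeta$ with $(\phi_\zeta(x),\Im\zeta)$ arbitrarily close to $(p,h)$.
Since $M_\zeta$ preserves base components, the second property follows from Lemma \ref{lem:positive}.

Now let $(\beta,\eta)\in T_xX_0$ be $\Omega_0$-orthogonal to all the residues.
By (\ref{eq:v}), $M_\zeta(\beta,\eta)$ is tangent to $E_1$ at every crossing with $E_1^*$.
Passing to the limit, we see that $(\beta,\eta+2\ii hK''_\beta a)$ is tangent to $E_1$ at every $p\in E_1^*$, for every $h>0$.
As the $\nu_p$ span, we get $K''_\beta a=0$, and
\[
\frac{\partial_\beta s}{d_ys(a)}+\frac{\nu_p(\eta+K_\beta y)}{\nu_p(a)}=0\qquad\text{on }E_1^*,
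\]
where $y$ is the coordinate of $p$.
Apart from $K''_\beta y$, everything here is holomorphic in $p$.
Applying $\overline\partial$ along $E_1^*$, we find that $\nu_p\circ K''_\beta$ vanishes on $\ker\nu_p$.
It also vanishes on $a\notin\ker\nu_p$, so it is zero.
Therefore $K''_\beta=0$, which means $\beta=0$.
Finally $\nu_p(\eta)=0$ for all $p$, and so $\eta=0$.
\end{proof}

The conclusion of Lemma \ref{lem:span} is an open condition on $(x,\mathbf{a})$, and $A$ is compact.
So it remains true for all $x$, with the same $\gamma_i$, after we move $\mathbf{a}$ to a nearby rational vector.
We then replace $\mathbf{a}$ by a large integral multiple, which divides the crossings and residues by a common positive number.
From now on we are in the following situation.

We have $\phi_1={\rm id}$.
There are $\ell>0$ and a finite cover of $A$ by small closed balls, on each of which we are given crossings $\zeta_1(x),\dots,\zeta_k(x)$ depending continuously on $x$.
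Their residues $w_1(x),\dots,w_k(x)$ have the two properties in Lemma \ref{lem:span}.
The $\zeta_l(x)$ lie in fixed small discs $D_l\Subset\{0<\Im\zeta<\ell\}$, whose closures are disjoint modulo $\Z$.
On a neighborhood of $\overline{D_l}$, the orbit of $x$ stays in a neighborhood $\mathcal{V}_l$ of one hypersurface $P_l$ as in \S 2.1, and meets $P_l$ only at $\zeta_l(x)$.

For an integer $m\geq1$ and a subset $\sigma\subset\{1,\dots,k\}\times\Z/m\Z$, set
\begin{equation}\label{eq:J}
J_\kappa(\sigma)=\frac1m\sum_{(l,j)\in\sigma}\exp\Bigl(\frac{2\pi\ii\,\kappa(\zeta_l+j)}{m}\Bigr)w_l\qquad(\kappa=0,1).
\end{equation}

\begin{lemma}\label{lem:control}
There are a closed polydisc $Q\subset\C^{2n}$ about $0$ and a constant $C_1$, both independent of $m$ and $x$, with the following property.
For any $y_0,y_1\in Q$ there is a subset $\sigma$ such that $y_1+J_1(\sigma)$ and the base component of $y_0+J_0(\sigma)$ have length at most $C_1/m$.
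\end{lemma}

\begin{proof}
By positive spanning, some combination of the $w_l$ with positive coefficients has base component zero.
Hence, if $Q$ is small, there are $\alpha_l\in[c,1/2]$ such that $y_0+\sum\alpha_lw_l$ has base component zero, where $c>0$ is uniform by compactness.
Shrinking $Q$ again, we find $\alpha'_l\in\C$ with $y_1+\sum\alpha'_lw_l=0$ and $|\alpha'_l|\leq\pi^{-1}\sin\pi c$.

Let $I_l\subset\R/\Z$ be a union of two non-overlapping arcs of length $\alpha_l/2$.
As the arcs move from opposite to adjacent positions, the modulus of $\int_{I_l}\exp(2\pi\ii\vartheta)\,d\vartheta$ goes from $0$ to $\pi^{-1}\sin\pi\alpha_l$.
After a rotation, we may therefore assume that this integral equals $\alpha'_l$.
Take $\sigma=\{(l,j)\mid j/m\in I_l\}$, and compare the sums in (\ref{eq:J}) with integrals.
\end{proof}

\subsection{The construction of the system}

Choose a disc $\Delta\subset T'$ through $0$, with coordinate $\tau$, such that $(dc_i/d\tau)(0)=\gamma_i$ for $i=1,2,3$.
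In this subsection all families are restricted to $\Delta$.
Lemma \ref{lem:flop} gives modifications $\mathcal{V}_l^+$ of the $\mathcal{V}_l$.
Set
\[
M=M_{\ii\ell},\qquad r=\exp(2\pi\ell/m),\qquad z=\exp(-2\pi\ii\zeta/m).
\]
Here $m$ is fixed so large that $rM$ maps all vectors of length at most $C_1/m$ into $\frac14Q$.
Let $\Sigma=\{-1\leq\Im\zeta\leq\ell+1\}/m\Z$.
Choose $\theta>1$ such that $U'\subset\Sigma$ and the annuli $U$ and $rU$ avoid all the discs $\overline{D_l}+j$.

We first perturb the orbits.
Fix one of the balls in the cover, a point $x_*$ in it, and a subset $\sigma$.
Take slightly smaller discs $D'_l\Subset D_l$ which still contain the crossings.
Glue
\[
\Bigl(\C/m\Z\ \setminus\bigcup_{(l,j)\in\sigma}(\overline{D'_l}+j)\Bigr)\times\mathcal{X}
\qquad\text{and}\qquad(D_l+j)\times\mathcal{V}_l^+\quad((l,j)\in\sigma)
\]
by the isomorphisms $\mathcal{V}_l^+\setminus P_l\cong\mathcal{V}_l\setminus P_l$.
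The result $\mathcal{Z}$ submerses onto $\C/m\Z\times\Delta$.
For $y\in X_0$ near $x_*$, the orbit $\zeta\mapsto\phi_\zeta(y)$ gives a section of $\mathcal{Z}$ near $\Sigma\times\{0\}$.
Although $\mathcal{Z}$ need not be Hausdorff, the section of $x_*$ over $\Sigma$ is compact and its points are separated by the projection.
So it has a Hausdorff neighborhood, in which we apply Lemma \ref{lem:siu}.
We obtain a holomorphic map $\widetilde\Phi(\zeta,y)\in\mathcal{Z}$ lying over $(\zeta,\tau(y))$, defined for $\zeta\in\Sigma$ and $y\in\mathcal{X}$ near $x_*$, which equals $\phi_\zeta(y)$ when $\tau(y)=0$.
For $\tau\neq0$, the fibers of $\mathcal{V}_l^+$ and $\mathcal{V}_l$ coincide, so we may regard $\widetilde\Phi$ as a map to $X_\tau$.
Since $A$ is compact, we need only finitely many of these maps.

Let $x\in A$ be near $x_*$, and let $\zeta$ lie outside the discs $\overline{D'_l}+j$.
The function
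\[
\psi_{x,\tau}^{-1}\circ\phi_{-\zeta}\bigl(\widetilde\Phi(\zeta,\psi_{x,\tau}(u))\bigr)-u
\]
is holomorphic in $(\zeta,u,\tau)$ and vanishes for $\tau=0$.
Hence
\begin{equation}\label{eq:F}
\widetilde\Phi(\zeta,\psi_{x,\tau}(\tau w))=\phi_\zeta\circ\psi_{x,\tau}\bigl(\tau(w+F(z)+O(\tau))\bigr)
\end{equation}
for a holomorphic function $F=F_{x,\sigma}$.
On $U\cup rU$, the function $F$ is bounded independently of $x$ and $\sigma$, and the error is uniform for bounded $w$.

Over $D_l+j$ with $(l,j)\in\sigma$, the map $\widetilde\Phi$ is holomorphic in the coordinates $y^+$ of Lemma \ref{lem:flop}.
There $F$ differs from $M_\zeta^{-1}\xi(\phi_\zeta(x))$ by a function holomorphic on the whole disc.
By Lemma \ref{lem:flop} and (\ref{eq:v}), $F$ extends meromorphically to $\Sigma$.
Its poles are the points $\zeta_l+j$ with $(l,j)\in\sigma$, and they are simple with ${\rm Res}\,F\,d\zeta=-w_l/(2\pi\ii)$.
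Let $F_\kappa^{\rm in}$ and $F_\kappa^{\rm out}$ be the coefficients of $z^\kappa$ in the Laurent expansions of $F$ on $U$ and on $rU$.
Since $dz/z=-2\pi\ii\,d\zeta/m$, the residue theorem gives
\begin{equation}\label{eq:jump}
F^{\rm out}_\kappa-F^{\rm in}_\kappa=J_\kappa(\sigma)\qquad(\kappa=0,1).
\end{equation}

Now fix a small $\tau\neq0$.
As the set of vertices, take a finite set $\mathcal{N}\subset A$ so dense that every point of the torus $\{b=0\}\subset X_\tau$ is of the form $\psi_{x,\tau}(\tau u)$ with $x\in\mathcal{N}$ and $u\in\frac14Q$.
For each $x\in\mathcal{N}$, choose a ball of the cover containing it and a nearby point $x_*$, and put
\[
\Psi_x(z,w)=\phi_\zeta\circ\psi_{x,\tau}(\tau w).
\]
An arrow $x\to x'$ is a pair $(\sigma,u)$, where $u\in\{0\}\times\C^n$ has length at most $C_2$ and
\[
\phi_{\ii\ell}\circ\psi_{x,\tau}(0)=\psi_{x',\tau}(\tau u).
\]
The constant $C_2$ is independent of $\tau$ and will be specified below.
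To this arrow we attach
\[
\Phi(z,w)=\widetilde\Phi(\zeta,\psi_{x,\tau}(\tau w)),\qquad p(z)=F(z),\qquad p'(z)=MF(rz)+u.
\]

Let us check $(c)$.
Given $x$ and $y_0,y_1\in Q$, take $\sigma$ as in Lemma \ref{lem:control}.
By (\ref{eq:jump}), the two vectors in $(c)$ are
\[
M(y_0+J_0(\sigma))+u\qquad\text{and}\qquad rM(y_1+J_1(\sigma)).
\]
The second lies in $\frac14Q$.
Write $M(y_0+J_0(\sigma))=(\beta,\eta)$.
Then $(\beta,0)\in\frac14Q$, and $\eta$ is bounded independently of $x$ and $\tau$.
Choose $x'\in\mathcal{N}$ and $u'\in\frac14Q$ such that $\psi_{x',\tau}(\tau u')$ is the translate of $\phi_{\ii\ell}\circ\psi_{x,\tau}(0)$ by $\tau\eta$.
Then $u=u'-(0,\eta)$ is bounded by a constant, which we take as $C_2$.
Thus $(\sigma,u)$ is an arrow, and the first vector equals $(\beta,0)+u'\in\frac12Q$.

The maps $p$ and $p'$ satisfy the bounds in Definition \ref{def:system} with a constant $C_0$ independent of $\tau$.
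So the type $(r,\theta,C_0,M,Q)$ does not depend on $\tau$.
Let $R'$ and $\varepsilon$ be given by Proposition \ref{prop:curve} for this type.
By (\ref{eq:M}), for each arrow and for bounded $w$ we have
\[
\phi_{\ii\ell}\circ\psi_{x,\tau}(\tau w)=\psi_{x',\tau}\bigl(\tau(Mw+u+O(\tau))\bigr).
\]
Together with (\ref{eq:F}), this gives
\begin{align*}
\Phi(z,w)&=\Psi_x\bigl(z,\,w+p(z)+O(\tau)\bigr),\\
\Phi(rz,w)&=\Psi_{x'}\bigl(z,\,Mw+p'(z)+O(\tau)\bigr)
\end{align*}
for $z\in U$, uniformly in the arrow and for $w$ in any fixed ball.
Inverting in $w$, we obtain $(a)$ and $(b)$ for all small $\tau\neq0$.
Hence $X_\tau$ carries a system of annuli of size $R'$ and error $\varepsilon$.

\subsection{End of the proof}

By Propositions \ref{prop:open} and \ref{prop:curve}, $X_t$ admits a somewhere dense map $\C^*\to X_t$ for every $t$ in a neighborhood of $\tau$ in the whole Kuranishi space $T$.
The periods of these manifolds fill a non-empty open set $\mathcal{U}\subset\mathbb{D}$.
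By $(iii)$ and Theorem \ref{thm:known} $(b)$, the period of $X$ lies in the open set $\Gamma\cdot\mathcal{U}$.
So do the periods of its small deformations.
By Theorem \ref{thm:known} $(a)$, each of these manifolds is bimeromorphic to one of the $X_t$.
A somewhere dense curve is not contained in the indeterminacy locus of a bimeromorphic map.
Its image under such a map is therefore holomorphic, and it is again somewhere dense.
\hfill$\Box$

\section{Some examples and proof of Corollary \ref{main_cor}}

\begin{example}\label{eg:hilb}
Let $S\to\mathbb{P}^1$ be a non-isotrivial elliptic K3 surface with a section.
The Hilbert scheme $S^{[n]}$ has a Lagrangian fibration over $\mathbb{P}^n$, whose general fiber is a product of $n$ fibers of $S$.
It is clearly non-isotrivial.
The Hilbert--Chow divisor is prime exceptional when $n\geq2$, and so is the section when $n=1$.
Here $b_2=23$ and $22$ respectively.
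\end{example}

\begin{example}\label{eg:others}
The types ${\rm Kum}_n$ ($n\geq2$), ${\rm OG}6$ and ${\rm OG}10$ have $b_2=7$, $8$ and $24$.
Each is represented by a symplectic resolution of a projective variety with an exceptional divisor, so $(ii)$ holds.

Each is also represented by a moduli space of one-dimensional sheaves, after passing to an Albanese fiber in the abelian cases and to a symplectic resolution in O'Grady's cases (\cite{Y}, \cite{PR}).
The supports move in the following linear systems: a polarization of type $(1,n+1)$ on a general abelian surface, $|2\Theta|$ on a general principally polarized abelian surface, and $|2H|$ on a general K3 surface with $H^2=2$.
The support map is a Lagrangian fibration.
The Jacobian of a smooth member of the system is isogenous to the corresponding fiber in the K3 case, and to its product with the fixed surface in the abelian cases.
All three systems contain irreducible nodal curves.
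For the first, see \cite{KLM}.
For the second, pull back a tangent plane section of the Kummer quartic.
For the third, pull back a conic tangent to the branch sextic.
Hence the Jacobians degenerate, and $(i)$ holds.
\end{example}

\begin{proof}[Proof of Corollary \ref{main_cor}]
By Examples \ref{eg:hilb} and \ref{eg:others}, Theorem \ref{main} applies to $X$.
The entire curve $f\circ\exp$ is somewhere dense, so it lies in no proper analytic subset.

A non-constant holomorphic map cannot have its image in a totally real submanifold.
In a family as in the statement, the parameters violating $(iii)$ therefore form, locally, a countable union of proper real analytic subsets, which has measure zero.
By the last assertion of Theorem \ref{main}, the conclusion holds on a neighborhood of every other parameter.
\end{proof}

For instance, Corollary \ref{main_cor} applies to an open set of full measure in the moduli space of double EPW sextics, and in that of Debarre--Voisin fourfolds.
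It also applies to every positive-dimensional moduli space of polarized manifolds of O'Grady's two types.

\begin{thebibliography}{CFSTZ}
\bibitem[B]{B} \textsc{B. Bakker}, A short proof of a conjecture of Matsushita, arXiv:2209.00604.
\bibitem[BD]{BD} \textsc{C. Bonatti, L. J. D\'iaz}, Persistent nonhyperbolic transitive diffeomorphisms, Ann. of Math., {\bf 143} (1996), 357--396.
\bibitem[BR]{BR} \textsc{D. Burns, M. Rapoport}, On the Torelli problem for k\"ahlerian K-3 surfaces, Ann. Sci. \'Ecole Norm. Sup., {\bf 8} (1975), 235--273.
\bibitem[BL]{BLu} \textsc{G. Buzzard, S. Lu}, Algebraic surfaces holomorphically dominable by $\C^2$, Invent. Math., {\bf 139} (2000), 617--659.
\bibitem[C]{C} \textsc{F. Campana}, Orbifolds, special varieties and classification theory, Ann. Inst. Fourier, {\bf 54} (2004), 499--630.
\bibitem[CW]{CW} \textsc{F. Campana, J. Winkelmann}, Dense entire curves in rationally connected manifolds, Algebr. Geom., {\bf 10} (2023).
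\bibitem[CFSTZ]{CFSTZ} \textsc{Y. Chen, S. Filip, S. Sun, V. Tosatti, J. Zhang}, Compact K\"ahler surfaces with semipositive anticanonical bundle, arXiv:2609.26716.
\bibitem[F]{F} \textsc{F. Forstneri\v{c}}, Stein Manifolds and Holomorphic Mappings, 2nd ed., Springer, 2017.
\bibitem[FN]{FN} \textsc{A. Fujiki, S. Nakano}, Supplement to ``On the inverse of monoidal transformation'', Publ. Res. Inst. Math. Sci., {\bf 7} (1971/72), 637--644.
\bibitem[GHS]{GHS} \textsc{T. Graber, J. Harris, J. Starr}, Families of rationally connected varieties, J. Amer. Math. Soc., {\bf 16} (2003), 57--67.
\bibitem[H]{H} \textsc{D. Huybrechts}, Compact hyperk\"ahler manifolds: basic results, Invent. Math., {\bf 135} (1999), 63--113; Erratum, {\bf 152} (2003), 209--212.
\bibitem[KL]{KL} \textsc{L. Kamenova, C. Lehn}, Non-hyperbolicity of holomorphic symplectic varieties, arXiv:2212.11411.
\bibitem[KLV]{KLV} \textsc{L. Kamenova, S. Lu, M. Verbitsky}, Kobayashi pseudometric on hyperk\"ahler manifolds, J. London Math. Soc., {\bf 90} (2014), 436--450.
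\bibitem[KLM]{KLM} \textsc{A. L. Knutsen, M. Lelli-Chiesa, G. Mongardi}, Severi varieties and Brill--Noether theory of curves on abelian surfaces, J. Reine Angew. Math., {\bf 749} (2019), 161--200.
\bibitem[K]{K} \textsc{T. Koike}, Toward a higher codimensional Ueda theory, Math. Z., {\bf 281} (2015), 967--991.
\bibitem[KT]{KT} \textsc{T. Koike, M. Takakura}, Ueda-type linearization of global complete intersections in compact K\"ahler manifolds, arXiv:2612.34962.
\bibitem[KU]{KU} \textsc{T. Koike, T. Uehara}, A gluing construction of K3 surfaces, arXiv:1903.01444.
\bibitem[Mar]{Mar} \textsc{E. Markman}, A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in Complex and Differential Geometry, Springer Proc. Math., {\bf 8} (2011), 257--322.
\bibitem[Mat]{Mat} \textsc{D. Matsushita}, On deformations of Lagrangian fibrations, in K3 Surfaces and Their Moduli, Progr. Math., {\bf 315} (2016), 237--243.
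\bibitem[PR]{PR} \textsc{A. Perego, A. Rapagnetta}, Deformation of the O'Grady moduli spaces, J. Reine Angew. Math., {\bf 678} (2013), 1--34.
\bibitem[S]{S} \textsc{Y.-T. Siu}, Every Stein subvariety admits a Stein neighborhood, Invent. Math., {\bf 38} (1976), 89--100.
\bibitem[U]{U} \textsc{T. Ueda}, On the neighborhood of a compact complex curve with topologically trivial normal bundle, J. Math. Kyoto Univ., {\bf 22} (1983), 583--607.
\bibitem[V1]{V1} \textsc{M. Verbitsky}, Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds, Duke Math. J., {\bf 162} (2013), 2929--2986; Errata, {\bf 169} (2020).
\bibitem[V2]{V2} \textsc{M. Verbitsky}, Ergodic complex structures on hyperk\"ahler manifolds, Acta Math., {\bf 215} (2015), 161--182; Erratum, arXiv:1708.05802.
\bibitem[Y]{Y} \textsc{K. Yoshioka}, Moduli spaces of stable sheaves on abelian surfaces, Math. Ann., {\bf 321} (2001), 817--884.
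\end{thebibliography}
\end{document}
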